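# The strongly coupled Fröhlich polaron: excitation spectrum, critical momenta and pinning threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Fröhlich polaron, without confinement or cutoff, as the coupling α tends to infinity. We prove that all energy bands are given by Bogoliubov theory, uniformly in the total momentum, as conjectured by Mitrouskas and Seiringer. We determine the momentum at which each band enters the continuum. For the ground state it is $(\sqrt{2m}+o(1))\alpha$, where $m$ is the Landau–Pekar constant. Finally, we show that in an external potential $\alpha^{-4}V$ the polaron becomes a Schrödinger particle. This gives the sharp threshold for binding by a weak well and identifies the limiting ground state.

## 1. Setting and results

Let $\mathcal F$ be the bosonic Fock space over $L^2(\mathbb R^3)$, with vacuum $\Omega$, number operator $N$, momentum $P_f$ and fields $\phi(f)=a(f)+a^*(f)$. Write $f_y=f(\cdot-y)$ and $v(y)=\pi^{-3/2}|y|^{-2}$, so that $\hat v(k)=(\sqrt2\pi|k|)^{-1}$. Put $h=1/\alpha$. The Fröhlich Hamiltonian on $L^2(\mathbb R^3;\mathcal F)$ and its fibre at total momentum $P$ are
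$$H=-\Delta+h^2N-h\phi(v_x),\qquad H(P)=(P-P_f)^2+h^2N-h\phi(v).$$
Let $\mu_1(P)\le\mu_2(P)\le\dots$ be the min-max values of $H(P)$. Put $E(P)=\mu_1(P)$ and $E=\inf\sigma(H)$.

The Pekar functional $\mathcal E(f)=\|\nabla f\|^2-\|v*|f|^2\|^2$, $\|f\|=1$, has minimum $e_{\rm P}$ and a positive radial minimizer $\psi$, which is a Schwartz function. Set
$$\varphi=v*\psi^2,\qquad m=\tfrac23\|\nabla\varphi\|^2,\qquad \nu=\sqrt{2m},\qquad L=-\Delta-2v*\varphi+\|\varphi\|^2-e_{\rm P}.$$
Then $\varphi\in H^s$ for all $s$, and $\|\varphi\|^2=-2e_{\rm P}$ by scaling. The operator $L\ge0$ has the simple isolated eigenvalue $0$, with eigenfunction $\psi$. Let $R$ be its inverse on $\psi^\perp$, with $R\psi=0$.

The operator $Bf=R^{1/2}(\psi\,(v*f))$ is injective. It is Hilbert–Schmidt because $\sup_{k'}\int|k|^{-2}(1+|k-k'|^2)^{-1}dk<\infty$. Let $(\xi_j)_{j\ge1}$ be a real orthonormal eigenbasis of $B^*B$, with eigenvalues $\kappa_1\ge\kappa_2\ge\dots>0$.

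We use the following known results.

- **(K1)** $E\to e_{\rm P}$ as $\alpha\to\infty$ [DV, LT].
- **(K2)** Nonnegative minimizing sequences of $\mathcal E$ converge in $H^1$ to $\psi$ after translations [Li, Lio].
- **(K3)** $\kappa_1=\kappa_2=\kappa_3=\frac14>\kappa_4$, and one can take $\xi_j=-2\partial_j\varphi/\nu$ for $j\le3$ [Le, MMS].
- **(K4)** $E=E(0)$, and $\sigma_{\rm ess}(H(P))=[E+h^2,\infty)$ for all $P$ [Mø, LMM].
- **(K5)** $E(P)$ is nondecreasing in $|P|$, and concave in $|P|^2$ where $E(P)<E+h^2$ [Po].
- **(K6)** $\lim_{P\to0}(E(P)-E)/|P|^2\le(1+o(1))h^4/2m$ [Br]. This is used only for Theorem 3.

Define
$$\omega_j=\sqrt{1-4\kappa_j},\qquad e_{\rm B}=\tfrac12\sum_{j\ge1}(\omega_j-1).$$
Let $0=\Lambda_1<\Lambda_2\le\dots$ list, with multiplicity, the sums $\sum_{j\ge4}n_j\omega_j$ with $n_j\in\mathbb N_0$ that are smaller than $1$. There are infinitely many, and $\Lambda_n\to1$.

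### Previous work

*Spectrum.* Brooks and Seiringer [BS1, BS2], together with the upper bound of [MMS], determined the lowest band $E(P)$ to order $\alpha^{-2}$. Mitrouskas and Seiringer [MS] proved upper bounds for the excited bands. They conjectured that these are sharp, and wrote that a matching lower bound "seems out of reach with current methods". For a confined polaron, the excitation spectrum was obtained in [BM].

*Critical momentum.* Schmidt [Sc] recently proved that, for every $\alpha$, the ground state disappears at a finite momentum. He left the dependence of this momentum on $\alpha$ open. The value $\sqrt{2m}\,\alpha$ was expected [MS], and was known as an asymptotic lower bound.

*Binding.* The pinning transition at fixed $\alpha$ was studied in [Sp, Lö]. For regular couplings, Falconi, Olgiati and Rougerie [FOR] showed that any fixed attractive well traps the polaron as $\alpha\to\infty$, with states converging to a mixture of Pekar minimizers. Betz, Schmidt and Sellke [BSS] obtained ground states at large finite coupling. Slowly varying potentials at fixed $\alpha$ are treated in [LS]. Effective dynamics were known up to times of order $\alpha^2$ [LMRSS].

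### New results

**Theorem 1 (excitation spectrum).** As $\alpha\to\infty$, uniformly in $n\ge1$ and $P\in\mathbb R^3$,
$$\mu_n(P)=e_{\rm P}+\alpha^{-2}\Big(e_{\rm B}+\min\Big\{\Lambda_n+\frac{|P|^2}{2m\alpha^2},\,1\Big\}\Big)+o(\alpha^{-2}).$$
In particular, the spectral gap of $H(0)$ is $(\omega_4+o(1))\alpha^{-2}$.

The lower bound for $n\ge2$ is new and proves the conjecture of [MS]. The proof does not use [BS1, BS2]. Unlike those papers, it gives no rate of convergence.

**Theorem 2 (critical momenta).** Suppose that $P/\alpha\to p$ and $\Lambda_n+|p|^2/2m>1$. Then, for large $\alpha$, $H(P)$ has at most $n-1$ eigenvalues in $(-\infty,E+\alpha^{-2}]$, counted with multiplicity. Consequently, $P_n(\alpha)=\sup\{|P|:\mu_n(P)<E+\alpha^{-2}\}$ satisfies
$$\lim_{\alpha\to\infty}P_n(\alpha)/\alpha=\sqrt{2m(1-\Lambda_n)}.$$

Theorem 2 excludes eigenvalues arbitrarily close to the continuum, so it does not follow from an energy expansion. For $p\neq0$ away from the band endpoints, Theorems 1 and 2 give the exact number of discrete eigenvalues.

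By Theorem 1, $E(P)$ is a simple eigenvalue for $|P|\le\sqrt m\,\alpha$ and large $\alpha$. Let $\Psi_P$ be its normalized eigenvector, with the phase fixed in Section 7, and put $\Psi_P=0$ for larger $|P|$. For $f\in L^2(\mathbb R^3)$, let $Jf$ be the state with fibre components $\hat f(P)\Psi_P$.

**Theorem 3 (effective particle and pinning).** Let $V$ be real and in the closure of $C_c^\infty$ in $L^{3/2}+L^\infty$. Put
$$\mathsf H=\alpha^4(H+\alpha^{-4}V-E),\qquad \mathsf h=-\frac{\Delta}{2m}+V*\psi^2 .$$

(a) $\|b(\mathsf H)-Jb(\mathsf h)J^*\|\to0$ for every $b\in C_0(\mathbb R)$. Moreover, $\|e^{-it\mathsf H}Jf-Je^{-it\mathsf h}f\|\to0$ for all $t$ and $f$.

(b) If $\|f\|=1$, the electron density matrix of $Jf$ converges in trace norm to
$$\gamma_f=\int|f(y)|^2\,|\psi_y\rangle\langle\psi_y|\,dy.$$
If $\inf\sigma(\mathsf h)<0$, then $H+\alpha^{-4}V$ has a unique ground state for large $\alpha$. Its electron density matrix converges to $\gamma_f$, where $f$ is the ground state of $\mathsf h$.

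(c) Let $0\ne V\in L^{3/2}$ with $V\le0$, and let $g(\alpha)=\sup\{g:H+gV\ge E\}$. Then
$$\lim_{\alpha\to\infty}\alpha^4g(\alpha)=g_*:=\inf_{0\neq f\in H^1}\frac{\|\nabla f\|^2}{2m\int(|V|*\psi^2)|f|^2}.$$
For fixed $g\geq0$ and large $\alpha$, the operator $H+g\alpha^{-4}V$ has a ground state if $g>g_*$ and has none if $g<g_*$.

Thus, for the physical coupling, the trapping studied in [FOR] sets in at depth exactly $g_*\alpha^{-4}$. At this scale the limiting mixture of Pekar minimizers has weight $|f(y)|^2dy$. Part (a) describes the dynamics on times of order $\alpha^4$.

**Method.** The main obstacle is the three translational zero modes. We regard a fibre eigenvector as a non-normalizable solution in the full space, and multiply it by an exponential weight in four field coordinates. This costs little energy, and translation invariance gives a virial identity that controls the zero modes. The weight destroys orthogonality, but Gram–Schmidt restores it without changing the sum of the eigenvalues.

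## 2. Preliminaries

We write $T[u]$ and $T[u',u]$ for quadratic forms, $\|u\|_N=\|(N+1)^{1/2}u\|$, and $\langle t\rangle=(1+|t|^2)^{1/2}$. In momentum space, $N_A=\int_Aa_k^*a_k\,dk$. Limits are taken along sequences $h\to0$, and we pass to subsequences freely. Constants do not depend on $h$. We often use the Schrödinger representation, in which all $\phi(f)$ with real $f$ are multiplication operators.

### Form bounds

Split $v=v^<+v^>$ at $|k|=K$. Then $\|v^<\|\le CK^{1/2}$, and $v^>=\operatorname{div}\zeta$ with $\|\zeta\|\le CK^{-1/2}$. Integration by parts in $x$ gives the Lieb–Yamazaki bound [LY]
$$|\langle u',a(v_x^>)u\rangle|\le CK^{-1/2}\big(\|u'\|_{H^1}\|u\|_N+\|u'\|_N\|u\|_{H^1}\big).\tag{1}$$
Taking $K=1$ gives the same bound for $a(v_x)$ with a fixed constant. Taking $K$ large gives
$$\tfrac12(1-\Delta+h^2N)\le H+C\le C'(1-\Delta+h^2N).\tag{2}$$
For bounded real $\theta=\theta(N)$, the difference $H[\theta u]-\operatorname{Re}H[\theta^2u,u]$ equals $h\operatorname{Re}\langle(\theta(N+1)-\theta(N))^2u,a(v_x)u\rangle$. Hence
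$$|H[\theta u]-\operatorname{Re}H[\theta^2u,u]|\le C\sup_n|\theta(n+1)-\theta(n)|^2\,(H+C)[u].\tag{3}$$
The same proofs apply to $H(P)$, uniformly in $P$, with $P_e=P-P_f$ in place of $-i\nabla$. They also apply to the operator $W^*HW$ defined next.

### Fluctuations

Let $W(f)=e^{a^*(f)-a(f)}$ and $W=W(\varphi/h)$. Then
$$\mathbb K:=h^{-2}(W^*HW-e_{\rm P})=h^{-2}L+N-h^{-1}\phi(v_x-\varphi).\tag{4}$$
Put $G_F=R\phi(v_x)(\psi\otimes F)$. Since $L^{1/2}G_F=\sum_jB\xi_j\otimes\phi(\xi_j)F$, we have
$$\|L^{1/2}G_F\|^2=\sum_j\kappa_j\|\phi(\xi_j)F\|^2\le C\|F\|_N^2.$$
Write $u=\psi\otimes F+hG$ with $G\in\psi^\perp\otimes\mathcal F$. Using $\int\psi(x)^2(v_x-\varphi)\,dx=0$ and completing the square,
$$\mathbb K[u]=\mathbb B[F]+\|L^{1/2}(G-G_F)\|^2+h^2N[G]-h\langle G,\phi(v_x-\varphi)G\rangle,\tag{5}$$
where $\mathbb B=N-\sum_j\kappa_j\phi(\xi_j)^2$.

Let $q_j=\phi(\xi_j)$ and $q=(q_1,q_2,q_3)$. Factor $\mathcal F=L^2(\mathbb R^3,dq)\otimes\mathcal F_\perp$ and $\Omega=\Omega_q\otimes\Omega_\perp$. The number operator of mode $j$ is $-\partial_{q_j}^2+q_j^2/4-1/2$, so
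$$\mathbb B=e_{\rm B}-\Delta_q+\mathbb B_\perp.\tag{6}$$
Here $\mathbb B_\perp$ is a sum of oscillators with frequencies $\omega_j$, $j\ge4$. It has min-max values $\Lambda_n$, the same form domain as $N$, and a positive Gaussian ground state $\Omega_{\rm B}$. From $q_j^2\le4a^*(\xi_j)a(\xi_j)+2$ and $\kappa_4<\frac14$ we get
$$\mathbb B+\tfrac14|q|^2+C\ge c(N+1).\tag{7}$$

We also use $\xi_0=\varphi/\|\varphi\|$, which is orthogonal to $\xi_1,\xi_2,\xi_3$. Put $r=q_0=\phi(\xi_0)$ and $\varrho=|q|+|r|$.

Fix $0<s\le\frac12$. By dilation, $H-sh^2N$ is unitarily equivalent to $(1-s)^{-2}$ times the Hamiltonian with parameter $h(1-s)^{3/2}$. So (K1) and $\|\varphi\|^2=-2e_{\rm P}$ give $H-e_{\rm P}\ge s(h^2N-\|\varphi\|^2)-Cs^2-o(1)$. Equivalently,
$$h^2\mathbb K\ge s\,(h^2N+h\|\varphi\|r)-Cs^2-o(1).\tag{8}$$

### Translations

Let $\Gamma_y=e^{-iy\cdot P_f}$ and $(T_y\Phi)(x)=\Gamma_y\Phi(x-y)$. The fibre components of $\Phi$ are
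$$\hat\Phi(P)=(2\pi)^{-3/2}\int e^{-iP\cdot x}\,\Gamma_{-x}\Phi(x)\,dx.$$
After the shift, translations act by $\tilde T_y=W^*T_yW=W((\varphi_y-\varphi)/h)T_y$. Thus
$$\tilde T_y\,x\,\tilde T_y^*=x-y,\qquad \tilde T_y\,q_i\,\tilde T_y^*=\phi((\xi_i)_y)-\tfrac2h\langle(\xi_i)_y,\varphi_y-\varphi\rangle.\tag{9}$$
In particular, $\tilde T_{hz}\to\tau_z$ strongly, where $(\tau_zF)(q)=F(q-\nu z)$.

### A penalized operator

In Sections 3–5 we assume $hP\to p$. The set $A$ is either empty or
$$A=\{k:|k-P|\le\beta/h\},\qquad 0<\beta\le\min\{1,|p|/4\}\ \text{ fixed}.$$
The second case is needed only for Theorem 2. Let $\lambda_1\le\lambda_2\le\dots$ be the min-max values of
$$\mathbb H=h^{-2}(H(P)-e_{\rm P})-e_{\rm B}+N_A.$$
The operator $\tilde N_A=W^*N_AW$ is obtained from $N_A$ by replacing $a_k$ with $a_k+\hat\varphi(k)/h$. Since $\varphi\in H^2$, we have $\|1_A\hat\varphi\|/h\to0$. Also, $N_A[F]\to0$ for each fixed $F$ with $\|F\|_N<\infty$.

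## 3. Trial states

We use a simplified version of the trial states in [MMS, MS].

**Proposition 4.** $\limsup\lambda_j\le\Lambda_j+|p|^2/2m$.

*Proof.* Let $X^\pm=\langle x\rangle^{-4}H^{\pm1}(\mathbb R^3;\mathcal F)$. All vectors in this proof have phonon number bounded independently of $h$. Between such vectors, normal ordering bounds $W(f)$ by $Ce^{-\|f\|^2/4}$. Since $\|\varphi_y-\varphi\|\ge c\min\{|y|,1\}$,
$$|\langle Y,\tilde T_{hz}\Xi\rangle|\le C\langle hz\rangle^{-4}e^{-c\min\{|z|^2,h^{-2}\}}\|Y\|_{X^-}\|\Xi\|_{X^+}\le C\langle z\rangle^{-4}\|Y\|_{X^-}\|\Xi\|_{X^+}.$$

For $\Xi\in X^+$ put $S_P\Xi=h^{-3/2}\widehat{W\Xi}(P)$. This is continuous in $P$ in the form norm. Fourier inversion gives
$$\langle S_P\Xi',S_P\Xi\rangle=(2\pi)^{-3}\int e^{ihP\cdot z}\langle\Xi',\tilde T_{hz}\Xi\rangle\,dz.\tag{10}$$
The same formula gives $\mathbb H[S_P\Xi',S_P\Xi]$ if $\Xi'$ on the right is replaced by $(\mathbb K-e_{\rm B}+\tilde N_A)\Xi'$.

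For $f\in\mathcal F_\perp$ with finitely many phonons, let $F=\Omega_q\otimes f$ and $\Xi_f=\psi\otimes F+hG_F$. By (1), $\phi(v_x)$ maps $X^+$ to $X^-$ at bounded phonon number. Also, $R$ maps $X^-$ to $X^+$. Indeed, $G=RY$ solves
$$(-\Delta+3|e_{\rm P}|)G=(1-|\psi\rangle\langle\psi|)Y+2(v*\varphi)G,$$
and $v*\varphi=O(\langle x\rangle^{-1})$, so each iteration gains one power of decay. Hence $G_F\in X^+$.

By (4), $\mathbb K\Xi_f=N\Xi_f-\phi(v_x-\varphi)G_F$. This converges in $X^-$ to a vector whose $\psi$-component is $\mathbb BF$, while $\tilde N_A\Xi_f\to0$. Dominated convergence in (10), together with (6), yields
$$\langle S_P\Xi_{f'},S_P\Xi_f\rangle\to Z_p\langle f',f\rangle,\qquad \mathbb H[S_P\Xi_{f'},S_P\Xi_f]\to Z_p\Big(\mathbb B_\perp+\frac{|p|^2}{2m}\Big)[f',f],\tag{11}$$
where $Z_p=\nu^{-3}|\hat\Omega_q(p/\nu)|^2>0$. These $f$ form a form core for $\mathbb B_\perp$, so the min-max principle concludes the proof. ∎

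## 4. Two lemmas

The first lemma reduces $\mathbb K$ to $\mathbb B$ once the coordinates $q$ and $r$ are controlled. It uses localization in the number of excitations, as in [LNSS].

**Lemma 5.** Let $u=u_h$ be unit vectors with
$$\mathbb K[u]\le C,\qquad \|qu\|^2\le C+o(1)\|u\|_N^2,\qquad h\|r^2u\|=o(1)\|u\|_N.$$
Then $\|u\|_N=O(1)$. Moreover, there are $F=F_h$ with $\|F\|_N=O(1)$ and
$$\|u-\psi\otimes F\|\to0,\qquad \mathbb B[F]\le\mathbb K[u]+o(1),\qquad N_A[F]\le N_A[u].$$

*Proof.* Take smooth functions with $\theta_1^2+\theta_2^2=1$, where $\theta_1=1$ on $[0,1]$ and $\theta_1=0$ on $[2,\infty)$. Fix a small $\varepsilon>0$ and put $u_i=\theta_i(h^2N/\varepsilon)u$. By (2) and (3),
$$\mathbb K[u]=\mathbb K[u_1]+\mathbb K[u_2]+O_\varepsilon(h^2).$$
The commutators of $\theta_i(h^2N/\varepsilon)$ with $q$ and $r^2$ are uniformly bounded, because its increments are $O(h^2/\varepsilon)$ and vanish for $N>2\varepsilon/h^2$.

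On $u_2$ we have $h^2N\ge\varepsilon$. Use (8) with $Cs\le\varepsilon/8$, and the bound $h\|\varphi\||r|\le\varepsilon/4+C_\varepsilon h^4r^4$. This gives
$$\mathbb K[u_2]\ge c_\varepsilon\|u_2\|_N^2-C_\varepsilon h^2\|r^2u_2\|^2\ge c_\varepsilon\|u_2\|_N^2-o(1)\|u\|_N^2.$$

Write $u_1=\psi\otimes F+hG$ as in (5). Then $h^2\|G\|_N^2\le3\varepsilon\|G\|^2$ and $\|G\|_{H^1}\le C\|L^{1/2}G\|$. By (1), the last term of (5) is at most $C\sqrt\varepsilon\|L^{1/2}G\|^2$ in absolute value. Therefore
$$\mathbb K[u_1]\ge\mathbb B[F]+\tfrac12\|L^{1/2}(G-G_F)\|^2-C\sqrt\varepsilon\|F\|_N^2.$$
By (7) and $\|qF\|\le\|qu\|+C$, the right side is at least
$$c(\|u_1\|_N^2+\|G\|^2)-C-o(1)\|u\|_N^2.$$

Adding the bounds for $u_1$ and $u_2$ shows that $\|u\|_N$ and $\|G\|$ are bounded. Hence $u_2\to0$ and $hG\to0$, and
$$\mathbb B[F]\le\mathbb K[u]+C\sqrt\varepsilon\|u\|_N^2+o(1).$$
Now let $\varepsilon\to0$ slowly. The last assertion holds because $N_A$ commutes with $N$ and with $|\psi\rangle\langle\psi|$. ∎

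To $\Theta\in\mathcal F$ we associate the non-normalizable wave
$$U_\Theta(x)=e^{iP\cdot x}\,W^*\Gamma_x\Theta.$$
It satisfies $\|U_\Theta(x)\|=\|\Theta\|$ and $\tilde T_yU_\Theta=e^{-iP\cdot y}U_\Theta$.

**Lemma 6.** For each $\varepsilon>0$ there are $\sigma,\ell,c>0$ with the following property. For small $h$, every unit vector $\Theta$ with $H(P)[\Theta]\le e_{\rm P}+\sigma$ satisfies
$$\int_{|x|\le\ell}\|1(h\varrho\le\varepsilon)U_\Theta(x)\|^2dx\ge c.$$

*Proof.* For unit $f\in H^1$ and real $Z\in L^2$ put
$$\mathcal G(f,Z)=\mathcal E(f)-e_{\rm P}+\tfrac12\|Z-v*|f|^2\|^2\ge0.$$
By (K2) we can choose $\sigma\le1$ so that $\mathcal G\le8\sigma$ implies, for some $y$, both $\||f|-\psi_y\|\le\frac12$ and $\|Z-\varphi_y\|\le\varepsilon/16$.

Fix a real $\eta\in C_c^\infty$ with $\|\eta\|=1$ and $\|\nabla\eta\|^2\le\sigma$. If $f$ is supported in $\operatorname{supp}\eta$, then such a $y$ lies in a fixed ball. Hence there is a fixed finite set $Y$ such that $\|Z-\varphi_y\|\le\varepsilon/8$ for some $y\in Y$.

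The unit vector $\Phi=\eta WU_\Theta$ has $H[\Phi]\le e_{\rm P}+2\sigma$. The set $\{v_x^<:x\in\operatorname{supp}\eta\}$ is compact in $L^2$. By (1) and (2), we can therefore fix $K$ and a real finite-rank projection $\Pi$ so that replacing $v_x$ by $\Pi v_x^<$ changes $H[\Phi]$ by at most $\sigma$. We include $(\xi_i)_y$ in the range of $\Pi$, for $0\le i\le3$ and $y\in Y$.

Let $Z=\frac h2\sum_i\phi(b_i)b_i$, where $(b_i)$ is a real orthonormal basis of $\operatorname{ran}\Pi$. Then $h^2N\ge\|Z\|^2-\frac12h^2\operatorname{rank}\Pi$. In the Schrödinger representation, $\Phi$ defines a probability measure on field configurations, and a normalized electron function $f$ for each configuration. For small $h$,
$$e_{\rm P}+4\sigma\ge\mathbb E\big[\|\nabla f\|^2+\|Z\|^2-2\langle Z^<,v*|f|^2\rangle\big].$$
The bracket equals $\mathcal E(f)+\|Z^<-v*|f|^2\|^2+\|Z^>\|^2$, which is at least $e_{\rm P}+\mathcal G(f,Z)$.

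By Markov's inequality, some $y\in Y$ has $\|Z-\varphi_y\|\le\varepsilon/8$ with probability at least $1/(2|Y|)$. On this event,
$$|h\phi((\xi_i)_y)-2\langle\xi_i,\varphi\rangle|\le\varepsilon/4\qquad(0\le i\le3).$$
Translating by $-y$ and applying $W^*$ gives the claim. ∎

## 5. The lower bound

**Proposition 7.** There is a constant $c_A$, equal to $0$ if $A=\emptyset$ and positive otherwise, such that for every $n$
$$\liminf\sum_{j\le n}\lambda_j\ge\sum_{j\le n}\min\Big\{\Lambda_j+\frac{|p|^2}{2m},\,1+c_A\Big\}.$$

*Proof.* **Step 1: the weight.** Fix $0<\delta\le1$ and put
$$\chi=\exp\big(-h^2\langle x\rangle-\delta\langle q\rangle-\delta\langle r\rangle\big),\qquad(\Theta,\Theta')_\chi=\langle\chi U_\Theta,\chi U_{\Theta'}\rangle.$$
Clearly $\|\chi U_\Theta\|\le Ch^{-3}\|\Theta\|$.

For $\Theta\in D(\mathbb H)$, the equation $(\mathbb K-e_{\rm B}+\tilde N_A)U_\Theta=U_{\mathbb H\Theta}$ holds against exponentially decaying test functions in the form domain. Test it with $\chi^2U_\Theta$. The weight commutes with the interaction; this is clear with an ultraviolet cutoff, which (1) removes. Also, $[a_k,\chi]=\sum_{i=0}^3\hat\xi_i(k)\partial_{q_i}\chi$. The IMS identity therefore gives
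$$(\mathbb K-e_{\rm B}+\tilde N_A)[\chi U_\Theta]\le\operatorname{Re}(\Theta,\mathbb H\Theta)_\chi+(h^2+4\delta^2)\|\chi U_\Theta\|^2.\tag{12}$$

**Step 2: orthogonalization.** Each $\lambda_j$ is a discrete eigenvalue of $\mathbb H$ or the bottom of its essential spectrum. So there are orthonormal vectors $\Theta_1,\dots,\Theta_n$ with
$$\|(\mathbb H-\lambda_j)\Theta_j\|\le e^{-1/h}.$$
By Proposition 4, $H(P)\le e_{\rm P}+Ch^2$ on their span. Lemma 6, applied with every $\varepsilon>0$, shows that on this span
$$\|\Theta\|\le e^{o(1/h)}\|\chi U_\Theta\|.$$

Apply Gram–Schmidt with respect to $(\cdot,\cdot)_\chi$ to obtain $\Theta_1',\dots,\Theta_n'$. Up to an exponentially small error, $(\mathbb H-\lambda_j)\Theta_j'$ lies in the span of $\Theta_1,\dots,\Theta_{j-1}$. Hence $(\Theta_j',\mathbb H\Theta_j')_\chi=\lambda_j+o(1)$. The vectors $u_j=\chi U_{\Theta_j'}$ are thus orthonormal, and by (12)
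$$(\mathbb K-e_{\rm B}+\tilde N_A)[u_j]\le\lambda_j+4\delta^2+o(1).\tag{13}$$
Until Step 6 we fix $j$ and write $u=u_j=\chi U$.

**Step 3: the virial identity.** For each $t>0$,
$$\|\varrho^21(h\varrho>t)u\|\le Ch^{-3}e^{o(1/h)}\sup_{s>t/h}s^2e^{-\delta s}\to0.$$
Since $\|\varrho u\|\le C\|u\|_N$ and $t$ is arbitrary,
$$h\|\langle\varrho\rangle^2u\|=o(1)\|u\|_N.\tag{14}$$

Let $M_l=q_l\langle q\rangle\chi^2$ for $l=1,2,3$. The quantity $\langle U,\tilde T_yM_l\tilde T_y^*U\rangle$ does not depend on $y$. We differentiate it in $y_l$ at $y=0$. This is allowed because $\|U(x)\|_N$ is bounded in $x$, and the derivatives of $M_l$ are bounded by $Ce^{-2h^2\langle x\rangle}$. By (9),
$$\Big\langle U,\Big(\frac\nu h\,\partial_{q_l}M_l+\partial_{x_l}M_l+\sum_{i=0}^3\phi(\partial_l\xi_i)\,\partial_{q_i}M_l\Big)U\Big\rangle=0.$$
All first derivatives of $M_l$ are bounded by $C\langle q\rangle^2\chi^2$. Summing over $l$ gives
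$$\Big|\Big\langle u,\Big(3\langle q\rangle+\frac{|q|^2}{\langle q\rangle}-2\delta|q|^2\Big)u\Big\rangle\Big|\le Ch\|\langle q\rangle^2u\|\,\|u\|_N=o(1)\|u\|_N^2.$$
Hence $\|qu\|^2\le C_\delta+o(1)\|u\|_N^2$.

Together with (13) and (14), this verifies the hypotheses of Lemma 5. We obtain $u=\psi\otimes F_h+o(1)$, with $\|u\|_N$ and $\|F_h\|_N$ bounded, and
$$(-\Delta_q+\mathbb B_\perp+N_A)[F_h]\le\lambda_j+4\delta^2+o(1).$$
Pass to a weak limit $F_h\rightharpoonup F$ and put $F'=F_h-F$.

**Step 4: the weak limit.** Fix $z$ and let $\ell_z(q)=\delta\langle q\rangle-\delta\langle q-\nu z\rangle$. By (9),
$$\tilde T_{hz}u=e^{-ihP\cdot z}e^{\ell_z+\ell'}u,\qquad|\ell'|\le\sum_{i=0}^3|\phi((\xi_i)_{hz}-\xi_i)|+o(1).$$
Both $u$ and $\tilde T_{hz}u$ are bounded in $\|\cdot\|_N$, so $\ell'u\to0$ and $\ell'\tilde T_{hz}u\to0$. The inequality $|e^t-1|\le|t|(1+e^t)$ therefore lets us drop $\ell'$. Moreover, $\tilde T_{hz}u=\psi\otimes\tau_z\Gamma_{hz}F_h+o(1)$. Thus
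$$\|\tau_z\Gamma_{hz}F_h-e^{-ip\cdot z}e^{\ell_z}F_h\|\to0.\tag{15}$$

In the limit, $\tau_zF=e^{-ip\cdot z}e^{\ell_z}F$ for all $z$. This forces
$$F=c_\delta\,e^{ip\cdot q/\nu-\delta\langle q\rangle}\otimes f,\qquad f\in\mathcal F_\perp,$$
where $c_\delta$ normalizes the first factor. Consequently,
$$(-\Delta_q+\mathbb B_\perp)[F]\ge\big(\mathbb B_\perp+|p|^2/2m\big)[f].$$

**Step 5: the mass lost in the limit.** We claim that
$$(-\Delta_q+\mathbb B_\perp+N_A)[F']\ge(1+c_A)\|F'\|^2-\delta^2-o(1).\tag{16}$$
Let $\Pi_1$ project onto the states of $\mathcal F_\perp$ with exactly one oscillator quantum. Since $\omega_i\to1$,
$$\mathbb B_\perp\ge1+\omega_4(1-\Pi_1)-\mathcal C$$
with $\mathcal C$ compact on $\mathcal F_\perp$. The number operator $N_q$ of the three zero modes has compact resolvent, so $\mathcal CF'\to0$. This proves (16) when $A=\emptyset$.

For $A\ne\emptyset$, it suffices to prove
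$$\|\Pi_1F'\|^2\le N_A[F']+C\beta^{-2}\big(\delta^2+\|\nabla_qF'\|^2\big)+o(1)\tag{17}$$
with $C$ independent of $\delta$. Then (16) holds with $c_A=\min\{\omega_4,\beta^2/C\}$.

Fix $n_0$. Let $\Pi_0=1(N_q\le n_0)\otimes|\Omega_{\rm B}\rangle\langle\Omega_{\rm B}|$, and define $\mathcal D:\mathcal F\to L^2(\mathbb R^3;\operatorname{ran}\Pi_0)$ by $(\mathcal D\Xi)(k)=\Pi_0a_k\Xi$. For $i\ge4$, the vector $a^*(\xi_i)\Omega_{\rm B}$ has norm at least $1$ and is a multiple of the one-quantum state of oscillator $i$. Hence
$$\|\Pi_1F'\|^2\le\|\mathcal DF'\|^2+\|F'\|_N^2/n_0.$$
Also, $\|1_A\mathcal DF'\|^2\le N_A[F']$.

It remains to bound $\mathcal DF'$ outside $A$. By the commutation relations, $\mathcal D\mathcal D^*-1$ is compact. So $\|\mathcal D\Xi_h\|\le\|\Xi_h\|+o(1)$ whenever $\Xi_h\rightharpoonup0$. Moreover, $a_k\Gamma_y=e^{-ik\cdot y}\Gamma_ya_k$ and $\|\Pi_0\Gamma_{hz}-\Pi_0\|\to0$. For $|z|\le1$ it follows that
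$$\|(e^{i(p-hk)\cdot z}-1)\mathcal DF'\|\le\|(e^{ip\cdot z}\Gamma_{hz}-1)F'\|+o(1)\le C(\delta+\|\nabla_qF'\|)+o(1).$$
The second inequality uses (15), which also holds for $F'$. Now square and average over $|z|\le1$. For $k\notin A$, the average of $|e^{i(p-hk)\cdot z}-1|^2$ is at least $c\beta^2$. Letting $n_0\to\infty$ after $h\to0$ proves (17).

**Step 6: summation.** The cross terms between $F$ and $F'$ vanish in the limit, and $\|F'\|^2\to1-\|f\|^2$. Restoring the index $j$, we have shown
$$\lambda_j+5\delta^2+o(1)\ge1+c_A+\big(\mathbb B_\perp+|p|^2/2m-1-c_A\big)[f_j].$$
The $u_j$ are orthonormal, so Bessel's inequality gives $\sum_{j\le n}|f_j\rangle\langle f_j|\le1$. This operator has rank at most $n$. By the min-max principle, the sum over $j$ of the last terms is at least
$$\sum_{j\le n}\min\{\Lambda_j+|p|^2/2m-1-c_A,\,0\}.$$
Let $\delta\to0$. ∎

### Proof of Theorem 1

Take $A=\emptyset$. Propositions 4 and 7 with $P=0$ and $n=1$ give $E=e_{\rm P}+h^2e_{\rm B}+o(h^2)$. By (K4) and Proposition 4,
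$$\limsup\lambda_j\le\min\{\Lambda_j+|p|^2/2m,\,1\}$$
whenever $hP\to p$. Proposition 7 then forces each $\lambda_j$ to converge to this value.

This proves the theorem uniformly for bounded $n$ and bounded $h|P|$. The remaining cases follow from $\mu_n(P)\le E+h^2$, monotonicity in $n$, the limit $\Lambda_n\to1$, and the monotonicity in (K5). ∎

Put $D(Q)=h^{-2}(E(Q)-E)$. By Theorem 1 and the concavity in (K5), there is $\gamma>0$ such that, for small $h$ and uniformly in $|Q|\le\sqrt m/h$,
$$(1-o(1))\frac{h^2|Q|^2}{2m}\le D(Q)\le\frac23,\qquad\mu_2(Q)\ge E(Q)+\gamma h^2.\tag{18}$$
For larger $|Q|$ we have $D(Q)\ge\gamma$.

## 6. Proof of Theorem 2

We first show that low-energy states of distant fibres are almost orthogonal. Put
$$w=(1+h^2N)^{1/2},\qquad\mathcal R(P)=\big(h^{-2}(H(P)-E)+1\big)^{-1}.$$

**Lemma 8.** (a) For $\Theta\in D(H(P))$, we have $\|P_ew\Theta\|+\|w^2\Theta\|\le C\|(H(P)+C)\Theta\|$.

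(b) Fix $c_0>0$. If $|P-P'|\ge c_0/h$ and $\Theta\in\operatorname{ran}1(H(P)\le E+1)$, then $\|\mathcal R(P')^{1/2}\Theta\|\le Ch^2\|\Theta\|$.

*Proof.* For (a), apply (3) with $\theta=\min\{w,M\}$ and use (2). This bounds $\|P_e\theta\Theta\|^2+\|\theta^2\Theta\|^2$ by $C\|\theta^2\Theta\|\|(H(P)+C)\Theta\|+C(H(P)+C)[\Theta]$. Let $M\to\infty$.

For (b), let $\|\Theta\|=1$ and $\Xi=1(|P_e|\ge c_0/2h)\Theta$. Put $t^2=\|P_e\Xi\|^2+\|w\Xi\|^2$. Then $\|\Xi\|\le Cht$, and
$$t^2=\langle\Xi,(H(P)+1)\Theta\rangle+h\langle\Xi,\phi(v)\Theta\rangle.$$
Split $v$ at $K=h^{-2}$. By (1), $v^>$ contributes at most $Cht$.

Cauchy–Schwarz and $\sup_{k'}\int\hat v(k)^2\langle k'-k\rangle^{-2}dk<\infty$ give, as in [FS],
$$h\|a(v^<)\Theta\|\le C\|\langle P_e\rangle w\Theta\|\le C.$$
Since $h\|v^<\|\le C$, the commutation relations also give $h\|a^*(v^<)\Theta\|\le C$. Hence $t^2\le C\|\Xi\|+Cht\le Cht$, and so $\|\Xi\|\le Ch^2$.

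The same estimate holds at $P'$. The conditions $|P-P_f|<c_0/2h$ and $|P'-P_f|<c_0/2h$ exclude each other, so $\|1(H(P')\le E+1)\Theta\|\le Ch^2$. Finally, (2) gives
$$\mathcal R(P')\le1(H(P')\le E+1)+Ch^2\langle P'-P_f\rangle^{-2},$$
and $\langle P'-P_f\rangle^{-1}\le Ch\langle P_e\rangle$. ∎

We use the standard pull-through formula
$$(H(P-k)+h^2)\,a_k\Theta=a_kH(P)\Theta+h\hat v(k)\Theta\tag{19}$$
and its adjoint, on vectors of bounded energy. It follows from the commutation relations with an ultraviolet cutoff. Lemma 8(a) and (1) allow the cutoff to be removed in the sense of forms.

Now let $hP\to p$ with $\Lambda_n+|p|^2/2m>1$, so that $p\ne0$. Take $\beta=\min\{1,|p|/4,\sqrt m\}$ and put
$$\mathcal H=h^{-2}(H(P)-E)-1\ge-1.$$

**Step 1: a gap for the penalized operator.** Suppose that $\liminf\lambda_n\le1$. Then Proposition 4 gives $\lambda_j\le\min\{\Lambda_j+|p|^2/2m,1\}+o(1)$ for all $j\le n$ along a subsequence. This contradicts Proposition 7, because $c_A>0$. So there is $0<\sigma<\gamma$ such that, for small $h$,
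$$\text{the $n$-th min-max value of }\mathcal H+N_A\text{ is at least }2\sigma.\tag{20}$$

**Step 2: a slow polaron and one fast phonon.** We use the same channel decomposition as Schmidt [Sc], with estimates that are uniform in the coupling. For $b\in L^2(\{|Q|\le\beta/h\})$ define
$$\mathcal Ib=\int b(Q)\,a^*_{P-Q}\Psi_Q\,dQ,\qquad\mathcal Sb=h^{-1}\int b(Q)\,\hat v(P-Q)\Psi_Q\,dQ.$$
Any measurable choice of phases will do here. By (19), $\mathcal H\mathcal I=\mathcal ID-\mathcal S$.

On $A$ we have $h^{-1}\hat v\le C$. By (19),
$$a_k\Psi_Q=h^{-1}\hat v(k)\big(\mathcal R(Q-k)^{-1}-D(Q)\big)^{-1}\Psi_Q.$$
By (18), the inverse here is at most $3\mathcal R(Q-k)$. For $k\in A$ and $|Q|,|Q'|\le\beta/h$, the momentum $Q-k$ is at distance at least $c/h$ from both $Q$ and $Q'$. Lemma 8(b) therefore gives
$$\|a_k\Psi_Q\|\le Ch^2,\qquad|\langle\Psi_{Q'},a_k\Psi_Q\rangle|\le Ch^4,\qquad\|(\mathcal H+2)^{-1/2}\Psi_Q\|\le Ch^2.$$

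The kernel of $\mathcal I^*\mathcal I-1$ is $\langle a_{P-Q'}\Psi_Q,a_{P-Q}\Psi_{Q'}\rangle$. Since $|Q|^{-2}$ is locally integrable in three dimensions, (18) gives $\|b\|_{L^1}^2\le Ch^{-3}D[b]$. Hence
$$\begin{gathered}|\langle b',(\mathcal I^*\mathcal I-1)b\rangle|\le Ch\,D[b']^{1/2}D[b]^{1/2},\\ |\langle\mathcal Ib,\mathcal Sb\rangle|+\|(\mathcal H+2)^{-1/2}\mathcal Sb\|^2\le Ch\,D[b].\end{gathered}\tag{21}$$
In particular, $\mathcal I$ is bounded and has closed range. Also,
$$(\mathcal H+2)^{-1}\mathcal I-\mathcal I(D+2)^{-1}=(\mathcal H+2)^{-1}\mathcal S(D+2)^{-1}\to0$$
in norm. By the Weierstrass theorem,
$$\|\theta(\mathcal H)\mathcal I-\mathcal I\theta(D)\|\to0\qquad\text{for }\theta\in C_0(\mathbb R).\tag{22}$$

**Step 3: phonons in $A$ belong to this channel.** Let $\mathcal Z=\operatorname{ran}1(\mathcal H\le\sigma)$. Define the bounded map $\mathcal X:\mathcal Z\to L^2(A;\mathcal F)$ by
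$$(\mathcal X\Theta)(k)=(1-|\Psi_{P-k}\rangle\langle\Psi_{P-k}|)\,a_k\Theta.$$
Formula (19) reads
$$a_k\Theta=\mathcal R(P-k)\big(a_k(\mathcal H+1)\Theta+h^{-1}\hat v(k)\Theta\big).$$
The gap in (18) and Lemma 8(b) give
$$\|\mathcal X\|\le\frac{1+\sigma}{1+\gamma}\|\mathcal X\|+Ch^2|A|^{1/2}.$$
Thus $\|\mathcal X\|\le Ch^{1/2}$, which means that
$$N_A[\Theta]\le\|\mathcal I^*\Theta\|^2+Ch\|\Theta\|^2\qquad(\Theta\in\mathcal Z).\tag{23}$$

**Step 4: counting eigenvalues.** Suppose that, along a sequence $h\to0$, we have $\mathcal H\le0$ on an $n$-dimensional space. Decompose its elements as $\Theta=\mathcal Ib+\Theta'$ with $\mathcal I^*\Theta'=0$. By (21),
$$\begin{aligned}0\ge\mathcal H[\Theta]&=\langle\mathcal Ib,\mathcal IDb-\mathcal Sb\rangle-2\operatorname{Re}\langle\Theta',\mathcal Sb\rangle+\mathcal H[\Theta']\\&\ge\tfrac12D[b]+\mathcal H[\Theta']-Ch(\mathcal H+2)[\Theta'].\end{aligned}$$
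So $\Theta\mapsto\Theta'$ is injective, and $\mathcal H[\Theta']\le Ch\|\Theta'\|^2$.

Take a real $\theta\in C_0(\mathbb R)$ equal to $1$ on $[-1,\sigma/2]$ and to $0$ on $[\sigma,\infty)$. Put $\Theta''=\theta(\mathcal H)\Theta'$. Since $\mathcal H\ge\frac\sigma2-(1+\frac\sigma2)\theta(\mathcal H)^2$, we have $\|\Theta''\|\ge c\|\Theta'\|$. So the $\Theta''$ form an $n$-dimensional subspace of $\mathcal Z$.

By (22), $\|\mathcal I^*\Theta''\|=o(1)\|\Theta''\|$. By (23), $\mathcal H+N_A\le\sigma+o(1)$ on this subspace. This contradicts (20) and proves the first assertion.

The case $n=1$ and (K5) show that $hP_n\le hP_1$ is bounded. The first assertion then gives $\limsup hP_n\le\sqrt{2m(1-\Lambda_n)}$. Theorem 1 gives the matching lower bound. ∎

## 7. Proof of Theorem 3

**Step 1: form factors.** We fix the phase of $\Psi_P$ by requiring positive overlap with $S_P(\psi\otimes\Omega)$, the momentum-$P$ component of Pekar's product state. The following argument shows that this overlap is nonzero.

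Let $f_0$ be a unit vector with finitely many phonons, $\varepsilon$-close to $\Omega_{\rm B}$ in form norm. Let $hP\to p$ with $h|P|\le\sqrt m$. By (11) and the gap in (18), $Z_p^{-1/2}S_P\Xi_{f_0}$ lies within $C\varepsilon+o(1)$ of $\mathbb C\Psi_P$. By (10), its overlap with $Z_p^{-1/2}S_P(\psi\otimes\Omega)$ tends to $\langle\Omega_\perp,\Omega_{\rm B}\rangle+O(\varepsilon)$, and $\langle\Omega_\perp,\Omega_{\rm B}\rangle>0$. So the phase is well defined for small $h$, and
$$\limsup\|\Psi_P-Z_p^{-1/2}S_P(\psi\otimes\Omega_q\otimes f_0)\|\le C\varepsilon.$$

Let $t_y$ translate the electron alone. Then
$$e^{-iy\cdot(P'-P_f)}S_{P'}\Xi=S_P\big(e^{i(P-P')\cdot x}t_y\Xi\big).$$
Use (10) and let $\varepsilon\to0$. For fixed $P,P',y$ we obtain
$$\langle\Psi_P,e^{-iy\cdot(P'-P_f)}\Psi_{P'}\rangle\to\langle\psi,e^{i(P-P')\cdot x}\psi_y\rangle.\tag{24}$$

By dominated convergence,
$$\langle Jf,e^{ik\cdot x}t_yJf\rangle\to\langle f,e^{ik\cdot x}f\rangle\langle\psi,e^{ik\cdot x}\psi_y\rangle=\operatorname{Tr}(\gamma_fe^{ik\cdot x}t_y).$$
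Integrating against Schwartz functions of $(k,y)$ gives convergence against a dense set of compact operators. The traces converge to $\operatorname{Tr}\gamma_f=1$, so the density matrices converge in trace norm. This is the first claim of (b).

**Step 2: Birman–Schwinger operators.** Put $\mathsf A=h^{-4}(H-E)$ and $\mathsf t=-\Delta/2m$. By (18), (K5) and (K6), $\mathsf A$ acts on $\operatorname{ran}J$ as multiplication by
$$h^{-2}D(P)=(1+o(1))|P|^2/2m,$$
uniformly in $P$. On $(\operatorname{ran}J)^\perp$ we have $\mathsf A\ge\gamma h^{-2}$. In particular, $\ker\mathsf A=\{0\}$.

Let $\lambda\ge0$. Write $\|V\|$ for the $L^{3/2}+L^\infty$ norm if $\lambda>0$. If $\lambda=0$, assume $V\in L^{3/2}$ and use that norm. Define
$$X_h=(\mathsf A+\lambda)^{-1/2}V(\mathsf A+\lambda)^{-1/2},\qquad X=(\mathsf t+\lambda)^{-1/2}(V*\psi^2)(\mathsf t+\lambda)^{-1/2}.$$
We claim that $X$ is compact and
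$$\|X_h-JXJ^*\|\to0.\tag{25}$$

By (2), $|V|\le C\|V\|(1+h^4\mathsf A)$. So $|V|^{1/2}(\mathsf A+\lambda)^{-1/2}$ has squared norm at most $Ch^2\|V\|$ on $(\operatorname{ran}J)^\perp$. On $\operatorname{ran}J$ its squared norm is at most $C\|V\|$. This follows from Sobolev's inequality for $x\mapsto\Gamma_{-x}(Jf)(x)$, whose gradient has norm at most $\|\nabla f\|$.

It therefore suffices to show $J^*X_hJ\to X$ for $V\in C_c^\infty$. The momentum-space kernel of $J^*VJ$ is
$$(2\pi)^{-3/2}\hat V(P-P')\langle\Psi_P,\Psi_{P'}\rangle.$$
By (24), the kernel of $J^*X_hJ$ converges pointwise to that of $X$. It is dominated by $C|\hat V(P-P')|/(|P||P'|)$, which lies in $L^2(\mathbb R^6)$. This gives Hilbert–Schmidt convergence and proves (25).

**Step 3: conclusion.** Take $\lambda>0$ so large that $\|X\|\le\frac12$. Then
$$(\mathsf H+\lambda)^{-1}=(\mathsf A+\lambda)^{-1/2}(1+X_h)^{-1}(\mathsf A+\lambda)^{-1/2}.$$
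In norm, $(\mathsf A+\lambda)^{-1/2}-J(\mathsf t+\lambda)^{-1/2}J^*\to0$ and $(1-J^*J)(\mathsf t+\lambda)^{-1/2}\to0$. With (25) and the Neumann series, this gives
$$\|(\mathsf H+\lambda)^{-1}-J(\mathsf h+\lambda)^{-1}J^*\|\to0.$$
The same holds for powers of the resolvents, and hence for all $b\in C_0(\mathbb R)$. Applying this to $b(s)$ and $e^{-its}b(s)$ gives the dynamical statement on the dense set of vectors $b(\mathsf h)f$. This proves (a).

If $\inf\sigma(\mathsf h)<0$, it is a simple isolated eigenvalue, with eigenfunction $f$. By (a), the bottom of $\sigma(\mathsf H)$ is then a simple eigenvalue for small $h$. Its eigenvector is $Jf+o(1)$, up to a phase. This completes (b).

For (c), take $\lambda=0$. Then $\alpha^4g(\alpha)=\|X_h\|^{-1}$, which tends to $\|X\|^{-1}=g_*$ by (25). For $g>g_*$, part (b) provides a ground state. For $g<g'<g_*$ and small $h$,
$$(1-g/g')\mathsf A\le\mathsf A+gV\le\mathsf A.$$
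So the spectrum of $\mathsf A+gV$ begins at $0$. This is not an eigenvalue, because $\ker\mathsf A=\{0\}$. ∎
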